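\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\En}{\mathcal{E}}
\newcommand{\Av}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Gen}{\mathcal{S}}
\newcommand{\Tr}{\mathcal{T}}

\begin{document}

\title{Spectral Gaps in Spaces of Finite Markov Cotype}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite graphs of arbitrarily large diameter are constructed whose
nonlinear spectral gap with respect to every Hadamard space is bounded
below by an absolute constant. The same graphs have a uniform gap with
respect to each metric space of finite metric Markov cotype, and it
follows that no such space is coarsely universal. The graphs have
unbounded degree. They are arc-transitive, and random walk on them takes
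arbitrarily long to leave a ball of radius 4.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a finite connected regular graph with vertex set $V$, path
metric $\rho$ and diameter $D$. Let $Z_0,Z_1,\dots$ be simple random walk
on $G$ started from a uniformly distributed vertex, and write
$T_r=\min\{t:\rho(Z_0,Z_t)>r\}$. Given a metric space $(X,d_X)$ and
$1\le q<\infty$, define $\gamma_q(G,X)$ to be the least $\gamma$ such that
every $f:V\to X$ satisfies
\begin{equation}\label{poin}
\frac1{|V|^2}\sum_{u,v\in V}d_X(f(u),f(v))^q\le
\gamma\, Ed_X(f(Z_0),f(Z_1))^q .
\end{equation}
When $X=\mathbb R$ and $q=2$ this is the reciprocal of the spectral gap.

Gromov \cite{g1} asked for geometric obstructions to coarse embedding into
infinite dimensional spaces, in particular into Hadamard spaces, that is,
complete CAT(0) spaces. Here $f:Y\to X$ is a coarse embedding if
\[
\psi_1(d_Y(y,y'))\le d_X(f(y),f(y'))\le \psi_2(d_Y(y,y'))
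\]
for some nondecreasing $\psi_1,\psi_2:[0,\infty)\to[0,\infty)$ with
$\psi_1$ unbounded. He later observed \cite{g2} that an obstruction is
provided by expanders with respect to $X$, meaning graphs $G_n$ of bounded
degree and unbounded size for which $\gamma_q(G_n,X)$ is bounded. A
classical expander need not be an expander with respect to a given
Hadamard space; see Kondo \cite{k}. Mendel and Naor \cite{mn3} constructed
expanders with respect to certain spaces of Kondo's kind, but it is an open
problem whether every Hadamard space admits one.

In Gromov's argument the bound on the degree serves only to ensure that
typical distances in $G_n$ tend to infinity. One may therefore drop it, and
ask whether there are any graphs at all whose typical distances tend to
infinity and which satisfy \eqref{poin} uniformly in all Hadamard spaces.
To our knowledge this too was unknown. The closest result is that of
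Eskenazis, Mendel and Naor \cite{emn}, who answered Gromov's question by
proving a sharp metric cotype inequality on the tori $\mathbb Z_{2m}^n$.
Their inequality controls pairs which differ in a single coordinate. No
uniform bound in \eqref{poin} is possible for these tori with the
$\ell_\infty$ metric as $m\to\infty$, as is seen by projecting onto one
circle.

We will answer the question for two classes of spaces, each containing the
Hadamard spaces. The first is the class treated in \cite{emn}. One calls
$X$ $q$-barycentric with constant $\beta$ if each finitely supported
probability measure $\mu$ on $X$ can be assigned a point $b(\mu)\in X$ so
that for all $x\in X$
\begin{equation}\label{bary}
d_X(x,b(\mu))^q+\beta^{-q}\int d_X(b(\mu),y)^q\,d\mu(y)\le
\int d_X(x,y)^q\,d\mu(y).
\end{equation}
Hadamard spaces satisfy this with $q=2$ and $\beta=1$; see Theorem 6.3 of
\cite{s}. The second class comes from Ball's work \cite{b} on Lipschitz
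extension, and we use the formulation of Mendel and Naor \cite{mn1},
\cite{mn2}. The space $X$ has metric Markov cotype $q$ with constant $N$
if, for every stationary reversible Markov chain $(Z_t)$ on a finite set
$V$, every integer $K\ge1$ and every $f:V\to X$, there is a $g:V\to X$ with
\begin{multline}\label{cot}
Ed_X(f(Z_0),g(Z_0))^q+K\,Ed_X(g(Z_0),g(Z_1))^q\\
\le\frac{N^q}{K}\sum_{t=1}^K Ed_X(f(Z_0),f(Z_t))^q .
\end{multline}
Exponents $q<1$ reduce to $q=1$ on replacing $d_X$ by $d_X^q$. Examples
include Hadamard spaces and uniformly convex Banach spaces \cite{mn1}, and
by a recent result \cite{o} the space $\ell_1$. Since $g$ may leave the
range of $f$, this property does not pass to subspaces \cite{mn1}. It is
thus not apparent that it places any restriction on the finite subsets of
$X$.

Recall that a graph is arc-transitive if its automorphism group acts
transitively on ordered pairs of adjacent vertices. In a finite connected
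graph of this kind at least half of all pairs of vertices are at distance
$D/2$ or more. We prove the following.

\begin{thm}\label{T1}
There are finite connected arc-transitive graphs $G_n$, with diameters
tending to infinity, such that
\[
\gamma_2(G_n,X)\le 400
\]
for every $n$ and every Hadamard space $X$. Moreover
$\sup_n\gamma_q(G_n,X)<\infty$ whenever $X$ has metric Markov cotype $q$
or is $q$-barycentric.
\end{thm}

\begin{thm}\label{T2}
There is a connected locally finite graph which does not embed coarsely
into any metric space of finite metric Markov cotype.
\end{thm}

The same graph fails to embed in any barycentric space, which gives another
proof of the non-universality theorem of \cite{emn}. Theorem \ref{T1} also
excludes embeddings which are only required to separate points on average;
this and other consequences are taken up in Section 4.

Both theorems rest on an exit time estimate. We construct arc-transitive
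graphs of arbitrarily large diameter on which $T_4$ is arbitrarily large
with high probability (Theorem \ref{T4}). Such graphs also limit the range
of a bound of Lee and Peres \cite{lp}. They proved that on a finite
transitive graph of degree $d$
\begin{equation}\label{LP}
E\rho(Z_0,Z_t)^2\ge ct/d
\end{equation}
up to the relaxation time, with $c=1/2$. They conjectured that \eqref{LP}
holds for $t\le cD^2$ with a universal $c>0$. The right side of \eqref{LP}
reaches the order $D^2$ only when $t$ has order $dD^2$, so one might expect
the longer range $t\le cdD^2$. The next result rules this out, along with
every range $t\le d\phi(D)$ in which $\phi(D)\to\infty$.

\begin{thm}\label{T3}
For every integer $L\ge1$ there are finite Cayley graphs of arbitrarily
large diameter on which $E\rho(Z_0,Z_t)^2\le82$ for all $t\le Ld$, where
$d$ is the degree.
\end{thm}

All of our graphs have very large degree. Theorem \ref{T1} therefore does
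not settle the existence of bounded degree expanders with respect to all
Hadamard spaces, and Theorem \ref{T3} does not decide the conjecture of Lee
and Peres in its stated range.

\section{Preliminaries and General Results}

In this section $G$ is a finite connected arc-transitive graph, and $X$ and
$q$ are fixed. For $f,g:V\to X$ put
\begin{align*}
\En(f)&=\big(Ed_X(f(Z_0),f(Z_1))^q\big)^{1/q},\\
\Delta(f,g)&=\big(Ed_X(f(Z_0),g(Z_0))^q\big)^{1/q},
\end{align*}
and let $\Av(f)$ be the $q$th root of the left side of \eqref{poin}. By
Minkowski's inequality $\Delta$ is a metric and
\begin{equation}\label{mink}
\Av(f)\le2\Delta(f,g)+\Av(g).
\end{equation}

The symmetry of $G$ enters through a standard averaging argument, whose
Hilbert space form appears for instance in \cite{lp}.

\begin{lem}\label{L1}
Let $(Y,Y')$ be a random pair of vertices whose law is invariant under the
automorphisms of $G$. Then for every $f:V\to X$
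\begin{equation}\label{avg}
Ed_X(f(Y),f(Y'))^q\le \En(f)^q\,E\rho(Y,Y')^q .
\end{equation}
In particular $\Av(f)\le D\,\En(f)$.
\end{lem}

\begin{proof}
Let $\sigma$ be a uniformly distributed automorphism of $G$ and set
\[
\ell(u,v)=\big(Ed_X(f(\sigma u),f(\sigma v))^q\big)^{1/q}.
\]
This satisfies the triangle inequality. If $u$ and $v$ are adjacent then
$(\sigma u,\sigma v)$ has the law of $(Z_0,Z_1)$, so $\ell(u,v)=\En(f)$.
Hence $\ell\le\En(f)\rho$. By invariance the left side of \eqref{avg}
equals $E\ell(Y,Y')^q$, and \eqref{avg} follows. For the last assertion take
$Y$ and $Y'$ independent and uniform.
\end{proof}

Next comes an iteration familiar from the fixed point theorems of Gromov
\cite{g2} and Naor and Silberman \cite{ns}.

\begin{lem}\label{L2}
Suppose there is a constant $A$ such that for every $f:V\to X$ some
$g:V\to X$ satisfies
\begin{equation}\label{half}
\Delta(f,g)\le A\,\En(f),\qquad \En(g)\le\En(f)/2 .
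\end{equation}
Then $\gamma_q(G,X)\le(4A)^q$.
\end{lem}

\begin{proof}
Applying \eqref{half} $j$ times in succession gives a function $g_j$ with
$\En(g_j)\le2^{-j}\En(f)$ and $\Delta(f,g_j)\le2A\,\En(f)$. By
\eqref{mink} and Lemma \ref{L1},
\[
\Av(f)\le(4A+2^{-j}D)\,\En(f).
\]
Now let $j\to\infty$.
\end{proof}

These lemmas turn a slow random walk into a spectral gap. The proof of part
(b) below adapts the martingale argument of Mendel and Naor \cite{mn1}.

\begin{prop}\label{P1}
Let $K\ge1$ be an integer and suppose that
\begin{equation}\label{slow}
E\rho(Z_0,Z_t)^q\le R^q\quad\text{for }0\le t\le K.
\end{equation}

\noindent{\rm(a)} If $X$ has metric Markov cotype $q$ with constant $N$, and
$K\ge(2NR)^q$, then $\gamma_q(G,X)\le(4NR)^q$.

\noindent{\rm(b)} If $X$ is $q$-barycentric with constant $\beta$, and
$K\ge(4\beta R)^q$, then $\gamma_q(G,X)\le(4R)^q$.
\end{prop}

\begin{proof}
Fix $f:V\to X$. In case (a), by \eqref{avg} and \eqref{slow}, the function
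$g$ supplied by \eqref{cot} satisfies
\[
\Delta(f,g)^q+K\En(g)^q\le(NR)^q\En(f)^q .
\]
Thus \eqref{half} holds with $A=NR$, and Lemma \ref{L2} applies.

In case (b) let $(Y_t)$ be the stationary lazy walk, which at each step
stays put with probability $1/2$ and otherwise moves to a uniform neighbor.
Set $f_0=f$, and let $f_{j+1}(u)=b(\mu_{j,u})$, where $\mu_{j,u}$ is the law
of $f_j(Y_1)$ given $Y_0=u$. Write
\[
\delta_j=\big(Ed_X(f_{j+1}(Y_0),f_j(Y_1))^q\big)^{1/q}.
\]
Let $0\le j<t\le K$. Condition on $Y_0,\dots,Y_{t-j-1}$ and apply
\eqref{bary} with $x=f(Y_0)$ and $\mu=\mu_{j,Y_{t-j-1}}$. On taking
expectations we obtain
\[
Ed_X(f(Y_0),f_{j+1}(Y_{t-j-1}))^q+\beta^{-q}\delta_j^q\le
Ed_X(f(Y_0),f_j(Y_{t-j}))^q .
\]
The law of $(Y_0,Y_t)$ is a mixture of the laws of $(Z_0,Z_s)$, $s\le t$.
Summing over $j$, and then using \eqref{avg} and \eqref{slow}, therefore
gives for all $t\le K$
\begin{equation}\label{tel}
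\Delta(f,f_t)^q+\beta^{-q}\sum_{j<t}\delta_j^q\le
Ed_X(f(Y_0),f(Y_t))^q\le R^q\En(f)^q .
\end{equation}
Taking $t=K$ we find an index $j<K$ with
$\delta_j\le\beta RK^{-1/q}\En(f)\le\En(f)/4$. For this index put
\[
a_0=\Delta(f_{j+1},f_j),\qquad
a_1=\big(Ed_X(f_{j+1}(Z_0),f_j(Z_1))^q\big)^{1/q},
\]
so that $\delta_j^q=(a_0^q+a_1^q)/2$. By Minkowski's inequality and
convexity,
\[
\En(f_j)\le a_0+a_1\le2\delta_j\le\En(f)/2 .
\]
Also $\Delta(f,f_j)\le R\,\En(f)$ by \eqref{tel} with $t=j$. Hence
\eqref{half} holds with $g=f_j$ and $A=R$.
\end{proof}

Condition \eqref{slow} is trivial when $R=D$. What we need is to have it
with $R$ bounded while both $K$ and $D$ are large.

\section{Main Results}

The graphs will be built from a family of sets in which two well chosen
members cover the union of many random members, although a great many
members are needed to cover everything.

Fix integers $K\ge2$ and $m\ge1$. Let $\Tr$ be the set of words of length at
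most $2m$ in the letters $1,\dots,K$. We regard $\Tr$ as a $K$-ary tree
rooted at the empty word $\varnothing$. Put
\[
\tau=|\Tr|,\qquad M=K^{K+2}\tau^2 .
\]
Since $K^{2m}\le\tau\le2K^{2m}$, we have $M>2^m\tau$ and $M>K\tau$. A
\emph{labelling} is a map $\theta:\Tr\to\{\pm1,\dots,\pm M\}$ for which
$v\mapsto|\theta(v)|$ is injective. Let $\Theta$ be the set of labellings,
and let
\[
\Omega=\Theta^{2^m-1}
\]
be the set of lists $\omega=(\omega_1,\dots,\omega_{2^m-1})$ of labellings.

For $0\le j\le2m$, say that $\theta$ \emph{appears to depth $j$} in a
labelling $\eta$ if there is a word $u$ of length at most $2m-j$ such that
$\eta(uv)=\theta(v)$ for every word $v$ of length at most $j$. Define
\[
w_j(\theta,\omega)=|\{i:\theta\text{ appears to depth $j$ in }\omega_i\}|,
\]
and note that this is nonincreasing in $j$. For $0\le l\le m$, say that
$\omega$ \emph{blocks $\theta$ at level $l$} if
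\begin{equation}\label{block}
w_{2m-l}(\theta,\omega)\ge1\quad\text{and}\quad
w_{m-a}(\theta,\omega)\ge2^a\ \text{ for }0\le a\le l.
\end{equation}
Blocking at level $m$ never occurs, because $w_0<2^m$. Finally set
\[
U(\theta)=\{\omega\in\Omega:\omega\text{ does not block $\theta$ at any
level}\},
\]
and let $\U=\{U(\theta):\theta\in\Theta\}$.

\begin{lem}\label{L3}
The family $\U$ has the following properties.

\noindent{\rm(a)} Some group of permutations of $\Omega$ preserves $\U$ and
acts transitively on it.

\noindent{\rm(b)} The members of $\U$ cover $\Omega$, but fewer than $2^m$ of
them never do.

\noindent{\rm(c)} Let $U_1,\dots,U_K$ be independent and uniform on $\U$.
With probability at least $1-K^{-K}$ there are $U^+,U^-\in\U$ such that
\begin{equation}\label{cover}
U_1\cup\dots\cup U_K\subset U^+\cup U^- .
\end{equation}
\end{lem}

\begin{proof}
The permutations $\sigma$ of $\{\pm1,\dots,\pm M\}$ with
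$\sigma(-y)=-\sigma(y)$ act transitively on $\Theta$ by composition. They
act on $\Omega$ coordinatewise, and
$w_j(\sigma\theta,\sigma\omega)=w_j(\theta,\omega)$. Thus
$U(\sigma\theta)=\sigma U(\theta)$, which proves (a). It also shows that
$U(\theta)$ is uniform on $\U$ when $\theta$ is uniform on $\Theta$.

A given $\omega$ uses fewer than $2^m\tau<M$ labels, so there is a $\theta$
whose root label occurs nowhere in $\omega$. Then $w_j(\theta,\omega)=0$ for
all $j$, and $\omega\in U(\theta)$. On the other hand $\omega$ blocks each
of its own coordinates at level $0$. Hence for any
$\theta_1,\dots,\theta_{2^m-1}$, not necessarily distinct, the point
$(\theta_1,\dots,\theta_{2^m-1})$ lies in none of the sets $U(\theta_i)$.
This proves (b).

For (c) we may take $U_k=U(\theta_k)$, with $\theta_1,\dots,\theta_K$
independent and uniform on $\Theta$. For $k\ne k'$ and $v,v'\in\Tr$ we have
$P(|\theta_k(v)|=|\theta_{k'}(v')|)=1/M$. So outside an event of probability
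at most $K^2\tau^2/M=K^{-K}$, the $K\tau$ numbers $|\theta_k(v)|$ are
distinct. Assume they are, and choose $y\in\{1,\dots,M\}$ different from all
of them. Define two labellings $\theta^+$ and $\theta^-$ by
\[
\theta^\pm(\varnothing)=\pm y,\qquad \theta^\pm(kv)=\theta_k(v),
\]
where $1\le k\le K$ and $v$ has length at most $2m-1$.

If $\theta^+$ or $\theta^-$ appears to depth $j\ge1$ in $\eta$ at the word
$u$, then $\theta_k$ appears to depth $j-1$ in $\eta$ at the word $uk$.
Furthermore $\theta^+$ and $\theta^-$ cannot both appear in $\eta$, since no
labelling takes both of the values $y$ and $-y$. Consequently, for all
$\omega$ and $k$,
\begin{equation}\label{add}
w_{j-1}(\theta_k,\omega)\ge w_j(\theta^+,\omega)+w_j(\theta^-,\omega),
\qquad1\le j\le2m.
\end{equation}

Now suppose that $\omega$ blocks $\theta^+$ at level $l^+$ and $\theta^-$ at
level $l^-$. Let $l=\min(l^+,l^-)$, so that $l\le m-1$. Both labellings
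satisfy the second condition in \eqref{block} for this $l$, and at least one
of them satisfies the first. By \eqref{add},
\[
w_{2m-l-1}(\theta_k,\omega)\ge1\quad\text{and}\quad
w_{m-a-1}(\theta_k,\omega)\ge2^{a+1}\ \text{ for }0\le a\le l.
\]
Since $2m-l-1\ge m$, the first of these also gives
$w_m(\theta_k,\omega)\ge1$. Hence $\omega$ blocks every $\theta_k$ at level
$l+1$. Passing to complements yields \eqref{cover} with
$U^\pm=U(\theta^\pm)$.
\end{proof}

Let $V=\mathbb F_3^{\Omega}$, and let $\Gen$ be the set of vectors whose
support is exactly a member of $\U$. By (a) and (b) the members of $\U$ all
have the same positive cardinality. Thus $0\notin\Gen$, and clearly
$\Gen=-\Gen$. We write $G(K,m)$ for the Cayley graph of the additive group
$V$ with respect to $\Gen$, and $|x|$ for $\rho(0,x)$.

\begin{thm}\label{T4}
The graph $G(K,m)$ is connected and arc-transitive, its diameter is at least
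$2^m$, and
\begin{equation}\label{exit}
P(T_4\le K)\le K^{-K}.
\end{equation}
For $1\le q\le K$ it satisfies \eqref{slow} with $R=5$.
\end{thm}

\begin{proof}
Let $H$ be the group of invertible linear maps of $V$ which preserve $\Gen$.
It contains all changes of sign of coordinates, and the permutations of
coordinates in Lemma \ref{L3}(a). Hence $H$ is transitive on $\Gen$.
Together with the translations this gives arc-transitivity.

Each element of $\mathbb F_3$ is a sum of two nonzero elements. Therefore a
vector whose support is contained in a member of $\U$ is a sum of two
elements of $\Gen$. If $\kappa(x)$ denotes the least number of members of
$\U$ which cover the support of $x$, it follows that
\begin{equation}\label{kappa}
\kappa(x)\le|x|\le2\kappa(x).
\end{equation}
By Lemma \ref{L3}(b) the graph is connected, and a vector of full support is
at distance at least $2^m$ from $0$.

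The increments $Z_k-Z_{k-1}$ are independent and uniform on $\Gen$, so their
supports $U_k$ are independent and uniform on $\U$. When \eqref{cover}
holds, $\kappa(Z_t-Z_0)\le2$ for every $t\le K$. Thus \eqref{exit} follows
from \eqref{kappa} and Lemma \ref{L3}(c). Finally, if $t\le K$ and $q\le K$
then
\[
E\rho(Z_0,Z_t)^q\le4^q+K^qP(T_4\le K)\le4^q+1\le5^q .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $G_n=G(400+n,n)$, which has diameter $D_n\ge2^n$. We apply Proposition
\ref{P1} with $R=5$. For a Hadamard space $q=2$ and $\beta=1$, so part (b)
gives $\gamma_2(G_n,X)\le400$ for every $n$. If $X$ has metric Markov cotype
$q$ with constant $N$, part (a) gives $\gamma_q(G_n,X)\le(20N)^q$ once
$400+n\ge\max(q,(10N)^q)$. If $X$ is $q$-barycentric, part (b) gives
$\gamma_q(G_n,X)\le20^q$ once $400+n\ge\max(q,(20\beta)^q)$. For the
finitely many remaining $n$ we have $\gamma_q(G_n,X)\le D_n^q$ by Lemma
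\ref{L1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
In $G_n$, the open balls of radius $D_n/2$ about two vertices at distance
$D_n$ are disjoint, and all balls of this radius have the same size. Hence
at least half of the ordered pairs $(u,v)$ have $\rho(u,v)\ge D_n/2$. By
\eqref{poin}, every map $f$ from $G_n$ to $X$ satisfies
\begin{equation}\label{sep}
\min_{\rho(u,v)\ge D_n/2}d_X(f(u),f(v))\le
\big(2\gamma_q(G_n,X)\big)^{1/q}\max_{\rho(u,v)=1}d_X(f(u),f(v)).
\end{equation}
Form a connected locally finite graph by joining $G_n$ to $G_{n+1}$ with a
single edge, for each $n$. It contains every $G_n$ isometrically. If it
embedded coarsely in a space $X$ of metric Markov cotype $q$, then
\eqref{sep} would give
\[
\psi_1(D_n/2)\le\big(2\gamma_q(G_n,X)\big)^{1/q}\psi_2(1).
\]
The left side is unbounded, while the right side is bounded by Theorem
\ref{T1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
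Take $V$, $\Gen$ and $H$ as in Theorem \ref{T4} and its proof, with $K$ and
$m$ to be chosen. Put $d=|H|$, so that $d\ge|\Gen|\ge|\U|\ge2^m$. Consider
the group $V\rtimes H$, with product
\[
(x,h)(x',h')=(x+hx',hh').
\]
Fix $s\in\Gen$. As generators take the $d-1$ elements $(0,h)$ with $h\ne I$,
which we call ordinary, and the involution $(s,-I)$, which we call special.
The Cayley graph has degree $d$. An ordinary step changes the second
coordinate to any other value, and a special step from $(x,h)$ adds
$hs\in\Gen$ to the first. Since $H$ is transitive on $\Gen$, the distance
from the identity to $(x,h)$ lies between $|x|$ and $2|x|+1$. In particular
the diameter is at least $2^m$.

By transitivity we may start the walk at the identity. Let
$\xi_1,\xi_2,\dots$ be the increments of the first coordinate at the
successive special steps. Condition on the walk up to the $(k-1)$st special
step, or up to time $0$ if $k=1$. With probability $1-1/d$ at least one
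ordinary step precedes the next special step. The last of these makes the
second coordinate uniform on $H$ with one point removed. Hence the
conditional law of $\xi_k$ is within $2/d$ of the uniform law on $\Gen$ in
total variation. It follows that $(\xi_1,\dots,\xi_K)$ is within $2K/d$ of a
sequence of independent uniform elements of $\Gen$.

Let $J$ be the number of special steps among the first $Ld$. It is binomial
with mean $L$, so $E(2J+1)^4\le C_L$ for a constant depending only on $L$.
Let $B$ be the event that $J>K$ or that $|\xi_1+\dots+\xi_k|>4$ for some
$k\le K$. By Markov's inequality and \eqref{exit},
\[
P(B)\le L/K+2K/d+K^{-K}.
\]
At any time $t\le Ld$ the walk is within distance $2J+1$ of the identity,
and off $B$ it is within distance $9$. By the Cauchy--Schwarz inequality its
mean square displacement is at most $81+(C_LP(B))^{1/2}$. This is at most
$82$ if we fix $K$ large enough and then take any sufficiently large $m$.
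\end{proof}

\section{Examples}

We first put Theorem \ref{T1} in quantitative form. Following \cite{n}, a
finite metric space $Y$ embeds into $X$ with $q$-average distortion $A$ if
there is a nonconstant $f:Y\to X$ such that
\[
\sum_{u,v\in Y}d_X(f(u),f(v))^q\ge
\Big(\frac{\|f\|_{\rm Lip}}A\Big)^q\sum_{u,v\in Y}d_Y(u,v)^q .
\]

\begin{prop}\label{P2}
Let $X$ have metric Markov cotype $q$ with constant $N$, or be
$q$-barycentric with constant $N$, where $N\ge1$. There are $c>0$ and graphs
with arbitrarily large vertex sets $V$, both depending only on $q$ and $N$,
with the following property. For every $0<\alpha\le1$, if $(V,\rho^\alpha)$
embeds into $X$ with $q$-average distortion $A$, then
\[
A\ge\frac{(\log\log|V|)^{c\alpha}}{80N}.
\]
\end{prop}

\begin{proof}
Let $K=\lceil(20N)^q\rceil$ and $G=G(K,m)$. Theorem \ref{T4} and Proposition
\ref{P1} give
\[
\Av(f)\le20N\,\En(f)\le20N\|f\|_{\rm Lip}.
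\]
At least half of all pairs are at distance $D/2$ or more, so the $q$th root
of the average of $\rho^{\alpha q}$ is at least $D^\alpha/4$. Thus
$A\ge2^{m\alpha}/(80N)$. On the other hand $|V|=3^{|\Omega|}$ and
$|\Omega|\le(2M)^{2^m\tau}$. Here $\tau\le2K^{2m}$, and $\log M=O(m)$ for
fixed $K$. For large $m$ we obtain
\[
\log\log|V|\le1+2^m\tau\log(2M)\le(2K)^{3m},
\]
and the result holds with $c=1/(3\log_2(2K))$.
\end{proof}

\begin{ex} Nonpositive curvature.\end{ex}

For $\alpha>1/2$, Hamming cubes and the quadrilateral inequality already
show that $\alpha$-snowflakes need not embed into Hadamard spaces with
bounded quadratic average distortion. That argument stops at $\alpha=1/2$,
where the cube embeds isometrically into Hilbert space. Proposition
\ref{P2}, with $q=2$ and $N=1$, gives the conclusion for every $\alpha>0$,
even when the Hadamard space is allowed to depend on the graph.

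\begin{ex} Nonnegative curvature.\end{ex}

Let $1<p<\infty$ and let $\mathcal P_p(\mathbb R^3)$ be the
$p$-Wasserstein space over $\mathbb R^3$. Andoni, Naor and Neiman \cite{ann}
proved that the $1/p$-snowflake of every finite metric space embeds into it
with distortion arbitrarily close to $1$. After dilating $\mathbb R^3$, this
gives maps from $G_n$ under which distances lie between $\rho^{1/p}$ and
$2\rho^{1/p}$. By \eqref{sep} and Theorem \ref{T1},
$\mathcal P_p(\mathbb R^3)$ does not have finite metric Markov cotype, and
does not embed coarsely into any space that does. For $p=2$ this is an
Alexandrov space of nonnegative curvature.

\begin{ex} Banach spaces of finite Rademacher cotype.\end{ex}

Using a construction of Kalton, Mendel and Naor \cite{mn1} found a subspace
of $\ell_1$ which has no finite metric Markov cotype. By \cite{o} that
failure disappears when the space is enlarged to $\ell_1$. In general no
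enlargement will do. It is shown in \cite{u} that some separable Banach
space of finite Rademacher cotype coarsely contains every separable metric
space. By Theorem \ref{T2} this Banach space does not embed coarsely into
any metric space of finite metric Markov cotype.

\end{document}
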